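\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Problem}[Thm]{Problem}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\KU}{\widetilde{KU}{}^*}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Extension theory of locally contractible compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Covering dimension and integral cohomological dimension coincide on compact ANRs. We show that local contractibility is not enough for this. There is an infinite-dimensional compactum of integral cohomological dimension at most $5$ which is locally contractible, and even locally equiconnected. It can be chosen contractible. It can also be chosen non-contractible with all homotopy groups trivial.

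The main idea is to weaken the ANR property. We ask for neighborhood extensions only over compacta having a suspension of a fixed $K$-acyclic finite complex as an absolute extensor, and we arrange that $X\times X\times I$ is such a compactum. The construction depends on Bousfield's theory of unstable $v_1$-periodicity. As an application, every closed manifold of dimension at least $11$ admits a cell-like map onto an infinite-dimensional locally equiconnected compactum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{Not}
A compactum is a compact metrizable space, and $I=[0,1]$. The cone and the unreduced suspension of $K$ are $CK$ and $SK$. The cone over $S^{-1}=\emptyset$ is a point. $H^*$ is \v Cech cohomology with integer coefficients, and $\KU$ is reduced complex $K$-theory. We fix an odd prime $p$ and put $d=2p-2$. The Moore space $S^k\cup_p e^{k+1}$, regarded as a polyhedron, is denoted by $M_k$.
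\end{Not}

We follow the terminology of Dydak's paper \cite{Dy}. Thus $L\in AE(X)$ says that maps from closed subsets of $X$ to $L$ extend over $X$. The inequality $\dim X\le n$ means $S^n\in AE(X)$. The inequality $\dim_\Z X\le n$ means $SP(S^n)\in AE(X)$, because the infinite symmetric product $SP(S^n)$ is a $K(\Z,n)$.

The two conditions differ. Dranishnikov \cite{D1} found an infinite-dimensional compactum with $\dim_\Z\le 3$, and Dydak and Walsh \cite{DW} found one with $\dim_\Z=2$. Theorem 9.3 of \cite{Dy} extends this to arbitrary infinite symmetric products. There are two classical situations in which no such example exists.

\begin{Thm}[see \cite{D2}, \cite{DK}, \cite{CDMV}]\label{classical}
If a compactum $X$ is finite-dimensional or is an ANR, then $\dim X=\dim_\Z X$.
\end{Thm}

Among finite-dimensional compacta, the ANRs are exactly the locally contractible ones. It is therefore natural to ask whether \ref{classical} holds for all locally contractible compacta. We will also consider a stronger condition, which goes back to Fox \cite{Fox} (see \cite{Du}).

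\begin{Def}
$X$ is \textbf{locally equiconnected} if there are a neighborhood $U$ of the diagonal in $X\times X$ and a map $\lambda:U\times I\to X$ such that
$$\lambda(x,y,0)=x,\qquad \lambda(x,y,1)=y,\qquad \lambda(x,x,t)=x.$$
It is \textbf{equiconnected} if one can take $U=X\times X$.
\end{Def}

ANRs are locally equiconnected, and locally equiconnected spaces are locally contractible. Borsuk \cite{B1} constructed a locally contractible compactum which is not an ANR. Cauty \cite{Ca} constructed a metric linear space, hence an equiconnected space, which is not an ANR. Both spaces contain cubes of all dimensions, so their cohomological dimension is infinite. On the other side, cell-like images of manifolds have finite cohomological dimension and are $LC^k$ for all $k$, but they need not be locally contractible at any point (see van Mill \cite{vM}). To our knowledge the question above has remained unanswered. We answer it in the negative.

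\begin{Thm}\label{main}
There are infinite-dimensional compacta $X$ and $X^+$ of integral cohomological dimension at most $5$ with the following properties:
\begin{enumerate}
\item $X^+$ is equiconnected. In particular, it is contractible and locally contractible.
\item $X$ is locally equiconnected and has trivial homotopy groups, but it is not contractible.
\end{enumerate}
\end{Thm}

Local contractibility of the image does not rescue the cell-like mapping problem either.

\begin{Thm}\label{mainCE}
Every closed manifold of dimension at least $11$ admits a cell-like map onto an infinite-dimensional locally equiconnected compactum. The map can be chosen not to be a shape equivalence.
\end{Thm}

Section 2 collects the geometric facts we need. Section 3 introduces the Adams map $M_{k+d}\to M_k$ and its mapping cone $V_k$. In Section 4 we define block complexes. They are built from cells of dimension at most $5$ and from cones over highly connected Moore spaces, and the gap between these two kinds of blocks bounds the cohomological dimension.

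The key step is \ref{cone}. It subdivides the cone over a Moore space into arbitrarily small blocks, at the price of composing with an iterate of the Adams map. The resulting refinements (Section 5) are not homotopy equivalences. However, they preserve $K$-theory, and maps from compacta $C$ with $V_k\in AE(C)$ can be lifted through them. In Section 6 we pass to an inverse limit $X$ and show that $X\times X\times I$ is one of those compacta. This produces the map $\lambda$. The proofs of \ref{main} and \ref{mainCE} are completed in Section 7.

Several ingredients are borrowed. Acyclic compacta made from Adams maps appear in Kahn \cite{Ka} and Taylor \cite{Ta}. Resolving a polyhedron simplex by simplex is the method of Edwards and Walsh \cite{Wa}. $K$-theory detects infinite dimension in \cite{D1}, and targets with finite homotopy groups are used in \cite{DW} and in Section 8 of \cite{Dy}. The deep input from homotopy theory is Bousfield's theorem \ref{Bousfield}.

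\section{Geometry of absolute extensors}

This section lists known results that will be used without proof. Note that $L\in AE(C)$ implies $L\in AE(B)$ for closed subsets $B$ of $C$.

\begin{Thm}[see \cite{Dy}, 2.2]\label{sum}
Suppose a compactum $C$ is a countable union of closed sets $C_i$ and $L$ is a CW complex. If $L\in AE(C_i)$ for all $i$, then $L\in AE(C)$.
\end{Thm}

\begin{Thm}[see \cite{DD}, and \cite{Dy}, 2.1 and 2.7]\label{susp}
Suppose $C$ is a compactum and $L$ is a connected CW complex. If $L\in AE(C)$, then $\Sigma L\in AE(C\times I)$. In particular, $\Sigma L\in AE(C)$.
\end{Thm}

\begin{Thm}[see \cite{B2}]\label{ANR}
If $Y$, $W$, and $K\subset W$ are compact ANRs and $\varphi:K\to Y$ is a map, then $Y\cup_\varphi W$ is a compact ANR. Every compact ANR is homotopy dominated by a finite complex. A map from a closed subset of a compactum to an ANR extends if some map homotopic to it extends.
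\end{Thm}

\begin{Thm}[Kuratowski--Dugundji, see \cite{B2}]\label{KD}
Suppose $Y$ is a compactum which is $LC^k$ for all $k$. If $B$ is closed in a compactum $C$ and $\dim(C\setminus B)<\infty$, then every map $B\to Y$ extends over a neighborhood of $B$.
\end{Thm}

\begin{Thm}[see \cite{D2}, 1.1]\label{criterion}
A compactum $X$ satisfies $\dim_\Z X\le n$ if and only if $H^{n+1}(X,A)=0$ for all closed subsets $A$ of $X$.
\end{Thm}

\begin{Thm}[Edwards--Walsh \cite{Wa}]\label{EW}
If $X$ is a compactum and $\dim_\Z X\le n$, then there is a cell-like map onto $X$ from a compactum of dimension at most $n$.
\end{Thm}

\begin{Thm}[see \cite{La}]\label{Lacher}
A cell-like map from a compact ANR onto a compactum is a weak homotopy equivalence, and its image is $LC^k$ for all $k$.
\end{Thm}

\v Cech cohomology, $K$-theory, and homotopy classes of maps into a finite complex all turn inverse limits of compacta into direct limits. Applying the Atiyah--Hirzebruch spectral sequence to an inverse sequence of polyhedra of bounded dimension gives the following.

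\begin{Prop}\label{AH}
If $Z$ is a finite-dimensional compactum and $\tilde H^*(Z)=0$, then $\KU(Z)=0$.
\end{Prop}

\section{Transition to periodic homotopy}

In this section all spaces have the homotopy type of CW complexes.

\begin{Thm}[Adams \cite{Ad}, Cohen--Neisendorfer \cite{CN}]
There is a map $\alpha:M_{2+d}\to M_2$ inducing an isomorphism in $K$-theory.
\end{Thm}

For $k\ge3$ the suspended map $M_{k+d}\to M_k$ is also denoted by $\alpha$, and its mapping cone is $V_k$. Put $V=V_3$. Then $V$ is a suspension, $V_k=\Sigma^{k-3}V$ is $(k-1)$-connected, and $\KU(V_k)=0$. The reduced homology groups of $V_k$ are finite, hence so are its homotopy groups.

The composite $\alpha^r:M_{k+rd}\to M_k$ is the \textbf{Adams iterate} of length $r\ge0$. The \textbf{periodic groups} of a pointed space $Y$ are the direct limits
$$\varinjlim_r\,[M_{k+rd},Y],\qquad k\ge3,$$
taken with respect to composition with $\alpha$.

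The nullification $P_VY$ is obtained from $Y$ by attaching cones over the spaces $V_k$ until all maps from these spaces become null-homotopic. A map is a \textbf{$V$-equivalence} if $P_V$ turns it into a homotopy equivalence. A space is \textbf{$V$-acyclic} if its nullification is contractible.

\begin{Thm}[see \cite{Bou}, and \cite{DF}, Chapters 1 and 4]\label{null}
\mbox{}
\begin{enumerate}
\item Each $V_k$ is $V$-acyclic, and attaching a cone along a map from $V_k$ is a $V$-equivalence.
\item Homotopy colimits preserve $V$-equivalences.
\item A map of connected spaces with $V$-acyclic homotopy fiber is a $V$-equivalence.
\item $SP(V)$ is $V$-acyclic.
\end{enumerate}
\end{Thm}

\begin{Thm}[Bousfield \cite{Bou}, Section 11; see also \cite{He}, Section 2]\label{Bousfield}
For every pointed connected space $Y$, the map $Y\to P_VY$ induces isomorphisms of periodic groups. Hence so does every $V$-equivalence of pointed connected spaces.
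\end{Thm}

\begin{Cor}\label{join}
Suppose $J$ is a compact polyhedron, possibly empty, $k\ge3$, and $f:M_k*J\to V_{11}$ is a map. Then $f\circ(\alpha^r*\id)$ is null-homotopic for all large $r$.
\end{Cor}

\begin{proof}
There is a homotopy equivalence $M_k*J\simeq M_k\wedge SJ$, natural in the first factor. So it suffices to consider maps $f:M_k\wedge T\to V_{11}$, where $T$ is a finite pointed complex. We use induction on the number of cells of $T$.

Let $T_0$ be the complement of a top cell, so that $T/T_0=S^i$. By induction, after composing with an Adams iterate we may assume that $f$ factors up to homotopy through $M_k\wedge S^i=M_{k+i}$. The periodic groups of $V_{11}$ vanish by \ref{null}(1) and \ref{Bousfield}. Therefore a further iterate kills $f$.
\end{proof}

\begin{Lem}\label{localize}
Suppose $Y$ is $3$-connected and $\pi_i(Y)$ is uniquely $p$-divisible for all large $i$. Then the localization $Y\to Y[1/p]$ is a $V$-equivalence.
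\end{Lem}

\begin{proof}
Since $H_3(V)=\Z/p$, the Dold--Thom Theorem shows that $K(\Z/p,3)$ is a homotopy retract of $SP(V)$. Thus it is $V$-acyclic. Applying \ref{null}(3) to path fibrations and to extensions of groups, we see that $K(G,i)$ is $V$-acyclic for finite Abelian $p$-groups $G$ and $i\ge3$. By \ref{null}(2) the same holds for all Abelian $p$-torsion groups $G$.

The homotopy groups of the fiber of $Y\to Y[1/p]$ are $p$-torsion groups. They vanish in degrees below $3$ and in all large degrees. So the fiber is $V$-acyclic by induction over its Postnikov tower, and \ref{null}(3) applies.
\end{proof}

\begin{Def}
Let $N\ge3$. A map $Y\to Z$ is \textbf{$N$-tame} if it is homotopic to a composite $Y\subset Y_1\to Z$ of the following kind. The space $Y_1$ is obtained from $Y$ by attaching, one after another, finitely many cones over spaces $V_k$ with $k\ge N$, and $Y_1\to Z$ is a homotopy equivalence.
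\end{Def}

Attaching maps can be transported along homotopy equivalences. Hence $N$-tameness is invariant under homotopy equivalence of maps, and it is preserved by composition and by homotopy cobase change.

\begin{Lem}\label{tame}
\mbox{}
\begin{enumerate}
\item An $N$-tame map is $N$-connected. It induces isomorphisms in $K$-theory, and isomorphisms of periodic groups for any base point.
\item The map from the mapping cone of $\alpha^r:M_{k+rd}\to M_k$ to a point is $k$-tame.
\item Suppose $Y\subset Z$ is an $N$-tame inclusion of compact ANRs, $C$ is a compactum with $V_N\in AE(C)$, and $B$ is closed in $C$. If $g:(C,B)\to(Z,Y)$ is a map, then $g|B$ extends to a map $C\to Y$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) follows from the properties of $V_k$ and from \ref{Bousfield}.

(2) Write $\alpha^r=\alpha^{r-1}\circ\alpha$. The cofiber sequence of a composite shows that the mapping cone of $\alpha^{r-1}$ is obtained, up to homotopy, from that of $\alpha^r$ by attaching a cone over $V_{k+(r-1)d}$. The mapping cone of $\alpha^0$ is contractible.

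(3) Let $Y_1$ be as in the definition. By \ref{ANR} there is a map $Z\to Y_1$ which is the identity on $Y$. So we may assume $Z=Y_1$. By induction we may assume $Z=Y\cup CV_k$, where $k\ge N$. Note that $V_k\in AE(C)$ by \ref{susp}.

Let $D$ be the closed half of the cone containing the vertex, and let $D_0\cong V_k$ be its base. Replace $g$ on $g^{-1}(D)$ by a map to $D_0$ which agrees with $g$ on $g^{-1}(D_0)$. The new map misses the vertex. Compose it with the retraction of the complement of the vertex onto $Y$.
\end{proof}

\section{Block complexes}

We now describe the spaces that will approximate our examples.

\begin{Def}
A \textbf{base} is a compact polyhedron $K$ of one of two kinds:
\begin{enumerate}
\item[a.] a sphere $S^i$ with $-1\le i\le4$;
\item[b.] a polyhedron homotopy equivalent to $M_k$ for some $k\ge11$.
\end{enumerate}
In case (b) we call $K$ a \textbf{Moore base} of degree $k$. We fix a homotopy equivalence $M_k\to K$, so that Adams iterates $M_{k+rd}\to K$ are defined.

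Suppose a space is obtained from a given one by attaching, one after another, finitely many cones $CK$ over bases. The images of the sets $CK\setminus K$ are its \textbf{blocks}. It has \textbf{level at least $N$} if all Moore bases used have degree at least $N$. A \textbf{block complex} is a space obtained in this way from the empty set.
\end{Def}

A \textbf{subcomplex} is a closed union of blocks. Equivalently, it is a union of blocks which contains, together with each of its blocks, the image of the attaching map of that block. The smallest subcomplex containing a block $c$ is its \textbf{carrier} $[c]$. The set $\partial c=[c]\setminus c$ is also a subcomplex, and $c$ has a characteristic map $(CK,K)\to([c],\partial c)$.

All subcomplexes are compact ANRs by \ref{ANR}. A block complex is obtained from any of its subcomplexes by attaching the remaining blocks in their original order.

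The next lemma says that a Moore space can be moved, after an Adams iteration, into its own $4$-skeleton enlarged by small blocks.

\begin{Lem}\label{resolution}
Suppose $K$ is a Moore base with a given triangulation, and $N\ge11$. There are a block complex $E$ of level at least $N$, a map $\eta:E\to K$, and a map $s:M_l\to E$ with $l\ge N$ such that:
\begin{enumerate}
\item all spherical bases of $E$ have dimension at most $3$;
\item $E$ is covered by subcomplexes $E_\sigma$, indexed by the simplices $\sigma$ of $K$, with $\eta(E_\sigma)\subset\sigma$;
\item $\eta\circ s$ is homotopic to an Adams iterate.
\end{enumerate}
\end{Lem}

\begin{proof}
We first construct an infinite CW complex $F=\bigcup_\sigma F_\sigma$ and a map $\eta:F\to K$, by induction on $\dim\sigma$. If $\dim\sigma\le4$, let $F_\sigma=\sigma$ and let $\eta$ be the identity there.

If $\dim\sigma\ge5$, start with the union of the $F_\tau$ over the proper faces $\tau$ of $\sigma$. Attach a cone along a cellular representative of every homotopy class of maps from $M_j$, for all $j\ge N$. Repeat this countably many times and call the union $F_\sigma$. Extend $\eta$ to a map $F_\sigma\to\sigma$, using the convexity of $\sigma$.

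Each $F_\sigma$ is $3$-connected, since it is obtained from the $4$-skeleton of $\sigma$ by attaching cones over $10$-connected complexes. For $j\ge N$ every map $M_j\to F_\sigma$ is null-homotopic. Hence $\pi_j(F_\sigma)$ is uniquely $p$-divisible for $j>N$. By \ref{localize}, each $F_\sigma\to F_\sigma[1/p]$ is a $V$-equivalence.

We have $F_\sigma\cap F_\tau=F_{\sigma\cap\tau}$, so $F$ is the homotopy colimit of the $F_\sigma$ over the face poset of $K$. Using a functorial localization, $\eta$ is identified with the composite
$$\hocolim_\sigma F_\sigma\longrightarrow\hocolim_\sigma F_\sigma[1/p]\longrightarrow\hocolim_\sigma\,\mathrm{pt}\simeq K.$$
The first map is a $V$-equivalence by \ref{null}(2). The spaces $F_\sigma[1/p]$ are simply connected and acyclic mod $p$. Therefore the second map is a mod $p$ homology equivalence of simply connected spaces, and so it induces isomorphisms of mod $p$ homotopy groups (see \cite{Ne}).

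By \ref{Bousfield}, $\eta$ induces isomorphisms of periodic groups. In particular, all sufficiently long Adams iterates $M_l\to K$ factor up to homotopy as $\eta\circ s$. Choose one with $l\ge N$.

A compact subset of $F$ meets only finitely many of the open simplices and open cones from which $F$ was built. The image of each attaching map is compact and lies in an earlier stage of the construction. By induction on the stage, $s(M_l)$ lies in a closed set $E$ which is a finite union of these simplices and cones. This $E$ is a block complex. Put $E_\sigma=E\cap F_\sigma$.
\end{proof}

\begin{Prop}\label{cone}
Suppose $K$ is a base, $h$ is a map from $CK$ to a metric space, $\epsilon>0$, and $N\ge11$. There are a space $W$ of level at least $N$, obtained from $K$ by attaching blocks, and a map $\omega:W\to CK$ which is the identity on $K$, such that:
\begin{enumerate}
\item Each block $b$ of $W$ lies in a closed set $W(b)$ such that $W(b)\setminus K$ is a union of blocks and $\diam h\omega(W(b))<\epsilon$.
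\item If $K$ is a sphere, then $W=CK$ and $\omega=\id$. If $K$ is a Moore base, then $W$ is homotopy equivalent rel $K$ to the mapping cone of an Adams iterate.
\end{enumerate}
\end{Prop}

\begin{proof}
If $K$ is a sphere, triangulate $CK$ finely. The blocks are the open simplices outside $K$, and $W(b)$ is the closure of $b$.

Let $K$ be a Moore base, and write $CK=K\times I/K\times\{1\}$. Choose a triangulation of $K$ and numbers $0=t_0<\dots<t_n=1$ so that the images under $h$ of all sets $\sigma\times[t_{i-1},t_i]$ have diameter less than $\epsilon$. Take $E$, $\eta$, and $s$ from \ref{resolution}, and put
$$W=K\cup_\eta(E\times I)\cup_s CM_l.$$
Here $E\times\{0\}$ is attached to $K$ by $\eta$, and the cone is attached to $E\times\{1\}$ by $s$. Collapsing the cylinder shows that $W$ is homotopy equivalent rel $K$ to the mapping cone of $\eta\circ s$. This is (2).

Define $\omega(e,t)=(\eta(e),t)$ on $E\times I$, and let $\omega$ send $CM_l$ to the vertex of $CK$.

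Each block $a$ of $E$, with base $J$, gives blocks $a\times\{t_i\}$ and $a\times(t_{i-1},t_i)$ for $1\le i\le n$. The former have base $J$. The latter have base $SJ$, because $CJ\times I$ is the cone over $CJ\times\partial I\cup J\times I\cong SJ$. By \ref{resolution}(1), $SJ$ is again a base. We attach these blocks following the order of the blocks of $E$, and we attach $CM_l$ last.

For the two blocks with index $i$ coming from $a\subset E_\sigma$, let $W(b)$ be the image of $E_\sigma\times[t_{i-1},t_i]$. For the last block, let $W(b)=(E\times\{1\})\cup CM_l$, which $\omega$ sends to a point. Then (1) holds.
\end{proof}

\section{Refinements of block complexes}

The aim of this section is to apply \ref{cone} to all blocks of a complex, keeping track of its subcomplexes.

\begin{Def}\label{refinement}
Let $\pi:X'\to X$ be a map of block complexes. Suppose each block of $X'$ is assigned a block of $X$, called its parent. For a union $A$ of blocks of $X$, let $A'$ be the union of the blocks whose parents lie in $A$. We call $\pi$ a \textbf{refinement} if the following conditions hold:
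\begin{enumerate}
\item For each subcomplex $A$ of $X$, the set $A'$ is a subcomplex of $X'$ and $\pi(A')\subset A$. The mapping cylinder of $\pi:A'\to A$ is denoted by $Z_A$.
\item For each block $c$ of $X$, the inclusion $Z_{\partial c}\cup[c]'\subset Z_{[c]}$ is a homotopy equivalence if the base of $c$ is a sphere, and is $k$-tame if the base of $c$ is a Moore base of degree $k$.
\end{enumerate}
\end{Def}

All the $Z_A$ are subspaces of $Z_X$, and $Z_A\cap Z_B=Z_{A\cap B}$.

\begin{Lem}\label{subtame}
If $\pi:X'\to X$ is a refinement and $X$ has level at least $N$, then $\pi:A'\to A$ is $N$-tame for each subcomplex $A$ of $X$.
\end{Lem}

\begin{proof}
Let $c$ be the last block of $A$, and put $B=A\setminus c$. Consider the inclusions
$$A'\subset Z_B\cup A'\subset Z_A.$$
The first is a cobase change of $B'\subset Z_B$, which is $N$-tame by induction on the number of blocks. The second is a cobase change of the inclusion in \ref{refinement}(2).
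\end{proof}

\begin{Lem}\label{lift}
Suppose $\pi:X'\to X$ is a refinement, $X$ has level at least $N$, and $C$ is a compactum with $V_N\in AE(C)$. For every map $g:C\to Z_X$ there is a map $g':C\to X'$ such that:
\begin{enumerate}
\item $g'=g$ on $g^{-1}(X')$;
\item if $A$ is a subcomplex of $X$ and $g(x)\in Z_A$, then $g'(x)\in A'$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $A_i$ be the union of the first $i$ blocks of $X$. We modify $g$ by descending induction on $i$. Suppose $g(C)\subset X'\cup Z_{A_i}$, and let $c$ be the $i$-th block. Put
$$C_1=g^{-1}(Z_{[c]}),\qquad B_1=g^{-1}(Z_{\partial c}\cup[c]').$$
By \ref{tame}(3), $g|B_1$ extends to a map $C_1\to Z_{\partial c}\cup[c]'$.

The closed sets $C_1$ and $g^{-1}(X'\cup Z_{A_{i-1}})$ cover $C$ and meet in $B_1$. So this extension, together with the restriction of $g$ to the second set, defines a map $C\to X'\cup Z_{A_{i-1}}$. It agrees with $g$ on $g^{-1}(X')$.

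If the value at $x$ has been changed and $g(x)\in Z_A$, then $g(x)\notin Z_{\partial c}$ forces $c\subset A$. Hence the new value lies in $Z_{[c]}\subset Z_A$. At the end of the induction we have a map to $X'$, and $X'\cap Z_A=A'$.
\end{proof}

Here is the way condition \ref{refinement}(2) will be checked.

\begin{Lem}\label{check}
Suppose $\pi$ satisfies \ref{refinement}(1). Let $c$ be a block of $X$ with base $K$ and characteristic map $\Phi$. Let $\beta:K_1\to K$ be the identity if $K$ is a sphere, and an Adams iterate otherwise. Assume that:
\begin{enumerate}
\item $[c]'$ is obtained from $(\partial c)'$ by attaching a compact ANR $W\supset K_1$ along $K_1$, and there is a map $\omega:W\to CK_1$, equal to the identity on $K_1$, such that $W$ and $\omega$ are as in \ref{cone}(2);
\item the composite $W\to[c]'\to[c]$ equals $\chi\circ\omega$, where $\chi:(CK_1,K_1)\to([c],\partial c)$ is homotopic to $\Phi\circ C\beta$ as a map of pairs.
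\end{enumerate}
Then \ref{refinement}(2) holds for $c$.
\end{Lem}

\begin{proof}
Collapse the mapping cylinders. The inclusion in question becomes the map
$$\partial c\cup_{\chi|K_1}W\longrightarrow[c]$$
given by the inclusion on $\partial c$ and by $\chi\circ\omega$ on $W$. Up to homotopy equivalence of maps we may replace $\chi$ by $\Phi\circ C\beta$. If $K$ is a sphere, the result is the identity of $[c]$.

Let $K$ be a Moore base of degree $k$. We may replace $W$ by the mapping cone of an Adams iterate $\gamma:K_2\to K_1$. Any two maps $W\to CK_1$ extending the identity of $K_1$ are homotopic rel $K_1$, so we may take $\omega$ to be induced by $C\gamma$. With $\varphi=\Phi|K$, our map is now
$$\partial c\cup_{\varphi\beta\gamma}CK_2\longrightarrow\partial c\cup_\varphi CK.$$
This is a homotopy cobase change of $K\cup_{\beta\gamma}CK_2\to CK$, which is $k$-tame by \ref{tame}(2).
\end{proof}

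\begin{Def}
A map $\pi:X'\to X$ satisfying \ref{refinement}(1) is a \textbf{shift} if each block $c$ of $X$ is the parent of exactly one block $c'$, and the hypotheses of \ref{check} hold with $W=CK_1$ and $\omega=\id$, where $K_1$ is the base of $c'$.
\end{Def}

Shifts are refinements by \ref{check}. A shift does not lower the level, and a composite of shifts is a shift.

\begin{Prop}\label{exist}
Let $X$ be a block complex with a metric.
\begin{enumerate}
\item For all $\epsilon>0$ and $N\ge11$ there is a refinement $\pi:X'\to X$ such that $X'$ has level at least $N$ and $\diam\pi([b])<\epsilon$ for all blocks $b$ of $X'$.
\item For every $r$ there is a shift $X'\to X$ in which all the Adams iterates $\beta$ have length at least $r$.
\end{enumerate}
\end{Prop}

\begin{proof}
We use induction on the number of blocks. Let $c$ be the last block of $X$, with base $K$, characteristic map $\Phi$, and attaching map $\varphi$. Put $Y=X\setminus c$, and choose $\pi:Y'\to Y$ by induction. In case (1) use $\epsilon/3$ in place of $\epsilon$.

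By \ref{subtame}, the map $(\partial c)'\to\partial c$ is $11$-tame. We apply \ref{tame}(1). If $K$ is a sphere, then $\varphi$ lifts to $(\partial c)'$ up to homotopy, and we put $\beta=\id$. If $K$ is a Moore base, then $\varphi\circ\beta$ lifts up to homotopy for all sufficiently long Adams iterates $\beta:K_1\to K$. In case (2) take one of length at least $r$.

In either case we obtain $\varphi':K_1\to(\partial c)'$ such that $\pi\varphi'$ is homotopic to $\varphi\beta$ in $\partial c$. Extending this homotopy gives a map
$$\chi:(CK_1,K_1)\to([c],\partial c)$$
with $\chi|K_1=\pi\varphi'$, homotopic to $\Phi\circ C\beta$ as a map of pairs.

In case (1), take $W$ and $\omega$ from \ref{cone}, applied to $K_1$, $\chi$, $\epsilon/3$, and $N$. In case (2), take $W=CK_1$ and $\omega=\id$. Put $X'=Y'\cup_{\varphi'}W$, extend $\pi$ by $\chi\circ\omega$, and let $c$ be the parent of all blocks of $W$. Condition \ref{refinement}(1) holds because $\varphi'(K_1)\subset(\partial c)'$ and $\chi(CK_1)\subset[c]$. Condition \ref{refinement}(2) holds by \ref{check}.

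It remains to estimate carriers in case (1). Let $b$ be a block of $W$. Take the union of the image of $W(b)$ in $X'$ and the carriers of all blocks of $Y'$ that meet $\varphi'(W(b)\cap K_1)$. This is a subcomplex containing $b$. Each of those carriers meets the image of $W(b)$, and $\pi$ maps each of these finitely many sets to a set of diameter less than $\epsilon/3$. Hence $\diam\pi([b])<\epsilon$.
\end{proof}

Shifts will be used to solve extension problems on products. Fix a subdivision of $I$, and let $e$ range over its vertices and open edges. The sets $c_1\times c_2\times e$ are the \textbf{product blocks} of $X\times X\times I$. A \textbf{product subcomplex} is a union $B$ of sets of the form $[c_1]\times[c_2]\times\bar e$. Given a shift $\pi:X'\to X$, let $B'$ be the corresponding union of the sets $[c_1]'\times[c_2]'\times\bar e$. It is a product subcomplex of $X'\times X'\times I$, and $\pi\times\pi\times\id$ maps it to $B$.

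\begin{Prop}\label{solve}
For every block complex $X$ and every subdivision of $I$ there is a shift $\pi:X'\to X$ with the following property. If $B$ is a product subcomplex of $X\times X\times I$ and $f:B\to V_{11}$ is a map, then the composite $B'\to B\to V_{11}$ extends over $X'\times X'\times I$.
\end{Prop}

\begin{proof}
There are finitely many product subcomplexes $B$, and each is a compact ANR. The homotopy groups of $V_{11}$ are finite, so each $B$ has only finitely many homotopy classes of maps to $V_{11}$. Extendability depends only on the homotopy class, and it survives further shifts. So it suffices to deal with one pair $(B,f)$.

We use induction on the number of product blocks outside $B$. Choose $c_1\times c_2\times e$ outside $B$ so that all other product blocks of $[c_1]\times[c_2]\times\bar e$ lie in $B$. Let $K_1$ and $K_2$ be the bases of $c_1$ and $c_2$. The product $CK_1\times CK_2\times\bar e$ is the cone over the join $K_1*K_2*\partial e$, and it is attached to $B$ by a map $\psi$ of this join. The map $f$ extends over the chosen block if $f\psi$ is null-homotopic.

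If $K_1$ and $K_2$ are spheres, then the join is a sphere of dimension at most $10$. Since $V_{11}$ is $10$-connected, $f$ extends.

Otherwise one of the bases, say $K_1$, is a Moore base. By \ref{join} there is $r$ such that $f\psi\circ(\beta_1*\id*\id)$ is null-homotopic for all Adams iterates $\beta_1$ of length at least $r$. Take a shift as in \ref{exist}(2), and let $\beta_1,\beta_2$ be the maps it uses for $c_1,c_2$. Let $\psi'$ be the attaching map of $c_1'\times c_2'\times e$.

Take the product of the two homotopies of pairs in the definition of a shift, and restrict it to the join. This is a homotopy from $(\pi\times\pi\times\id)\circ\psi'$ to $\psi\circ(\beta_1*\beta_2*\id)$. It stays in $[c_1]\times[c_2]\times\bar e$ and misses the chosen block, so it stays in $B$. Therefore the composite $B'\to B\to V_{11}$ extends over $c_1'\times c_2'\times e$.

In both cases the number of remaining product blocks has dropped by one.
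\end{proof}

\section{Extension properties of inverse limits}

Fix a non-empty block complex $L$. We construct refinements $\pi_j:X_{j+1}\to X_j$ and metrics $d_j$ on $X_j$, starting from $X_0=L$ with any metric.

For even $j$, choose $\pi_j$ by \ref{exist}(1) so that $X_{j+1}$ has level at least $13+j$ and $\diam\pi_j([b])<2^{-j}$ for all its blocks $b$. For odd $j$, let $\pi_j$ be the shift provided by \ref{solve}, with $I$ divided into $j$ equal parts. In both cases choose a metric $\rho$ on $X_{j+1}$ of diameter at most $2^{-j}$, and put
$$d_{j+1}(x,y)=d_j(\pi_jx,\pi_jy)+\rho(x,y).$$

Then $X_j$ has level at least $11+j$, and the maps $\pi_j$ do not increase distances. Let $\mu_j$ be the largest diameter of a carrier in $X_j$. We have $\mu_{j+1}\le2^{1-j}$ for even $j$ and $\mu_{j+1}\le\mu_j+2^{-j}$ for odd $j$. Hence $\sum\mu_j<\infty$.

Let $X(L)$ be the inverse limit, with projections $p_j:X(L)\to X_j$. In the rest of this section $X=X(L)$.

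\begin{Prop}\label{cdim}
$\dim_\Z X\le5$.
\end{Prop}

\begin{proof}
Let $A$ be closed in $X$. Every element of $H^6(X,A)$ comes from $H^6(X_j,U)$ for some $j$ and some closed neighborhood $U$ of $p_j(A)$. For $l>j$, let $B$ be the union of the carriers of the blocks of $X_l$ that meet $p_l(A)$. If $l$ is large, then the bonding map sends $B$ into $U$. So our element comes from $H^6(X_l,B)$.

That group is zero, since $H^6(CK,K)=\tilde H^5(K)=0$ for every base $K$. Now apply \ref{criterion}.
\end{proof}

\begin{Prop}\label{square}
$V_{11}\in AE(X\times X\times I)$.
\end{Prop}

\begin{proof}
Let $F$ be closed in $X\times X\times I$ and let $f:F\to V_{11}$ be a map. Put $q_j=p_j\times p_j\times\id$. For some $j$ there are a closed neighborhood $U$ of $q_j(F)$ and a map $g:U\to V_{11}$ such that $f$ is homotopic to $g\circ q_j|F$.

For odd $l>j$, let $B\subset X_l\times X_l\times I$ be the union of those sets $[c_1]\times[c_2]\times\bar e$ for which $c_1'\times c_2'\times e$ meets $q_{l+1}(F)$. Each of these sets meets $q_l(F)$. So, if $l$ is large, the bonding map sends $B$ into $U$. By the choice of $\pi_l$, the composite
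$$B'\to B\to U\to V_{11}$$
extends over $X_{l+1}\times X_{l+1}\times I$. Since $q_{l+1}(F)\subset B'$, the map $f$ is homotopic to a map which extends over $X\times X\times I$. Therefore $f$ extends.
\end{proof}

\begin{Thm}\label{extend}
Suppose $C$ is a compactum with $V_{11+j}\in AE(C)$, $B$ is closed in $C$, and $f:B\to X$ is a map. If $p_jf$ extends over $C$, then so does $f$.
\end{Thm}

\begin{proof}
For $l\ge j$ we construct extensions $g_l:C\to X_l$ of $p_lf$ such that
$$d_l(\pi_lg_{l+1}(x),g_l(x))\le2^{-l}+\mu_l\qquad\text{for all }x\in C.$$
The map $g_j$ is given.

Suppose $g_l$ has been constructed. Let $Z$ be the mapping cylinder of $\pi_l$, and let $r:Z\to X_l$ be its collapse. Define
$$G:C\times\{0\}\cup B\times I\to Z$$
to be $g_l$ on $C\times\{0\}$, and to run along the segments of the cylinder from $p_lf$ to $p_{l+1}f$ on $B\times I$. Since $Z$ is an ANR, $G$ extends over $C\times\{0\}\cup O\times I$ for some open neighborhood $O$ of $B$. For $x\in B$ we have $rG(x,t)=g_l(x)$. So, shrinking $O$, we may assume that $rG(x,t)$ is within $2^{-l}$ of $g_l(x)$ for all $x\in O$ and $t\in I$.

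Choose $u:C\to I$ equal to $1$ on $B$ and with support in $O$, and put $g(x)=G(x,u(x))$. Then $g|B=p_{l+1}f$, and $rg$ is within $2^{-l}$ of $g_l$.

By \ref{susp} we have $V_{11+l}\in AE(C)$. Let $g_{l+1}:C\to X_{l+1}$ be the map obtained from $g$ by \ref{lift}. It extends $p_{l+1}f$. Each point $g(x)$ lies in $Z_{[c]}$ for some block $c$ of $X_l$, and then both $rg(x)$ and $\pi_lg_{l+1}(x)$ lie in $[c]$. This gives the required estimate.

For fixed $i$, the composites of $g_l$ with the bonding maps $X_l\to X_i$ form a uniformly Cauchy sequence, and they all agree with $p_if$ on $B$. Their limits are compatible with the bonding maps. They define a map $C\to X$ extending $f$.
\end{proof}

\begin{Def}
Let $\CC$ be the class of compacta $C$ such that $V_k\in AE(C)$ for some $k$. A space $Y$ is a \textbf{neighborhood extensor for $\CC$} if every map to $Y$ from a closed subset of some $C\in\CC$ extends over a neighborhood of that subset.
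\end{Def}

The class $\CC$ contains all finite-dimensional compacta. It is closed under passing to closed subsets and, by \ref{susp}, under multiplication by $I$.

\begin{Lem}\label{LEC}
If a compactum $Y$ is a neighborhood extensor for $\CC$ and $Y\times Y\times I\in\CC$, then $Y$ is locally equiconnected.
\end{Lem}

\begin{proof}
Let $\Delta$ be the diagonal of $Y\times Y$. The three conditions on $\lambda$ define a map to $Y$ from the closed set $Y\times Y\times\{0,1\}\cup\Delta\times I$. This map extends over a neighborhood. That neighborhood contains $U\times I$ for some neighborhood $U$ of $\Delta$.
\end{proof}

\begin{Cor}\label{ANE}
$X(L)$ is a neighborhood extensor for $\CC$, and it is locally equiconnected. If $L$ is contractible, then $X(L)$ is equiconnected.
\end{Cor}

\begin{proof}
Let $B$ be closed in $C\in\CC$ and let $f:B\to X$ be a map. Choose $j$ with $V_{11+j}\in AE(C)$. The map $p_jf$ extends over a closed neighborhood of $B$, since $X_j$ is an ANR. By \ref{extend}, $f$ extends over the same neighborhood. Local equiconnectedness follows from \ref{square} and \ref{LEC}.

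If $L$ is contractible, then it is an absolute retract. In that case \ref{extend}, with $j=0$ and $C=X\times X\times I$, extends the map in the proof of \ref{LEC} over all of $X\times X\times I$.
\end{proof}

\section{Cohomological dimension of locally contractible compacta}

It remains to choose $L$ so that $X(L)$ is infinite-dimensional.

\begin{Lem}\label{phantom}
Suppose $A$ is a subcomplex of $L$ homotopy equivalent to $M_{12}$. Define subcomplexes $A_j\subset X_j$ by $A_0=A$ and $A_{j+1}=A_j'$, and let $A_\infty\subset X(L)$ be their inverse limit. Then $A_j$ is $(11+j)$-connected, $\tilde H^*(A_\infty)=0$, and $\KU(A_\infty)\ne0$. In particular, $A_\infty$ is infinite-dimensional.
\end{Lem}

\begin{proof}
The maps $A_{j+1}\to A_j$ are $11$-tame by \ref{subtame}. By \ref{tame}(1), every $A_j$ is $10$-connected, and
$$\KU(A_\infty)\cong\KU(M_{12})\ne0.$$
Since $A_j$ has level at least $11+j$, its blocks contribute no homology in degrees $6,\dots,11+j$. So $A_j$ is $(11+j)$-connected by the Hurewicz Theorem. Passing to the limit gives $\tilde H^*(A_\infty)=0$. The last assertion follows from \ref{AH}.
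\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be obtained by attaching $CM_{11}$ to a point. It is a block complex with two blocks, and $L\cong SM_{11}\simeq M_{12}$. In particular, $L$ is also a Moore base. Let $L^+=CL$ be the block complex obtained by attaching one more cone along the identity of $L$. Put
$$X=X(L),\qquad X^+=X(L^+).$$

Both spaces have $\dim_\Z\le5$ by \ref{cdim}, and both are infinite-dimensional by \ref{phantom}. By \ref{ANE}, $X$ is locally equiconnected and $X^+$ is equiconnected.

By \ref{phantom}, $\KU(X)\ne0$, so $X$ is not contractible. Finally, let $f:S^i\to X$ be a map, $i\ge0$, and take $j\ge i$. Then $X_j$ is $i$-connected by \ref{phantom}, so $p_jf$ extends over the disk $D^{i+1}$. Also $V_{11+j}\in AE(D^{i+1})$. By \ref{extend}, $f$ extends over $D^{i+1}$.
\end{proof}

To pass to manifolds we adapt a theorem of Kruse and Liebnitz \cite{KL} on ANRs.

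\begin{Lem}\label{KL}
Suppose $X$ is a closed subset of a compactum $Q$ and $Q\setminus X$ is an ANR. Suppose there are a neighborhood $U$ of $X$ and a homotopy $h:U\times I\to Q$, stationary on $X$, from the inclusion to a retraction onto $X$. If $X$ is a neighborhood extensor for $\CC$, then so is $Q$.
\end{Lem}

\begin{proof}
Let $B$ be closed in $C\in\CC$ and let $f:B\to Q$ be a map. Put $B_0=f^{-1}(X)$. We may assume $B_0\ne\emptyset$. Embed $Q$ in the Hilbert cube, and extend $f$ to a map $F$ from $C$ to that cube.

Since $Q\setminus X$ is an ANR, $f|B\setminus B_0$ extends to a map $f_1:O\to Q\setminus X$, where $O$ is a closed neighborhood of $B\setminus B_0$ in $C\setminus B_0$. Shrinking $O$, we arrange that
$$\dist(f_1(x),F(x))\le\dist(x,B_0)\qquad\text{for }x\in O.$$
Then $f_1$ and $f|B_0$ together form a continuous map on the compactum $O\cup B_0$.

Below, $\Int O$ and $\Fr O$ are taken in $C\setminus B_0$. Choose a closed neighborhood $O_1\subset\Int O$ of $B\setminus B_0$ in $C\setminus B_0$. Choose a function $u:O\to I$ equal to $0$ on $O_1$ and to $1$ on $\Fr O$. Choose a closed neighborhood $D$ of $B_0$ in $C$ with $f_1(D\cap O)\subset U$. Define $f_2$ on $(D\cap O)\cup B_0$ by
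$$f_2(x)=h(f_1(x),u(x))\ \text{ for }x\in D\cap O,\qquad f_2|B_0=f|B_0.$$
This map is continuous at the points of $B_0$ because $h$ is stationary on $X$.

It sends the closed set $(D\cap\Fr O)\cup B_0$ into $X$. That restriction extends to a map into $X$ defined on a closed neighborhood of this set in the compactum $D\setminus\Int O$, which belongs to $\CC$. Together with $f_2$ we obtain a map on a closed neighborhood $G$ of $B_0$ in $C$, and it agrees with $f_1$ on $G\cap O_1$. Its union with $f_1|O_1$ extends $f$ over the neighborhood $G\cup O_1$ of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainCE}]
Let $P$ be a closed manifold of dimension $m\ge11$, and let $X$ be the compactum constructed in the proof of \ref{main}. By \ref{EW} there is a cell-like map $g:Z\to X$ with $\dim Z\le5$. Embed $Z$ in a coordinate ball of $P$, and put
$$Q=P\cup_gX.$$
The quotient map $q:P\to Q$ is cell-like. The compactum $Q$ contains $X$, so it is infinite-dimensional.

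The space $X$ is locally contractible, and $Q\setminus X\cong P\setminus Z$ is finite-dimensional. By \ref{KD} there is a retraction $r$ of a closed neighborhood $U_1$ of $X$ onto $X$. Consider the map
$$U_1\times\{0,1\}\cup X\times I\to Q$$
which is the inclusion at level $0$, is $r$ at level $1$, and is the projection on $X\times I$. By \ref{Lacher} and \ref{KD} it extends over a neighborhood in $U_1\times I$. That neighborhood contains $U\times I$ for some neighborhood $U$ of $X$. By \ref{KL}, $Q$ is a neighborhood extensor for $\CC$.

The set $Q\setminus X$ is a countable union of closed $m$-cells. Hence $Q\times Q\times I$ is a countable union of compacta each of which embeds in $X\times X\times I^{2m+1}$. By \ref{square}, \ref{susp}, and \ref{sum},
$$V_{11+2m}\in AE(Q\times Q\times I).$$
So $Q$ is locally equiconnected by \ref{LEC}.

Finally, $\tilde H^*(Z)=0$ by \ref{phantom} and the Vietoris--Begle Theorem. Thus $\KU(Z)=0$ by \ref{AH}, while $\KU(X)\ne0$. The map $q$ induces a homeomorphism $P/Z\to Q/X$. If $q$ induced an isomorphism in $K$-theory, then so would $g$, by the Five Lemma. Therefore $q$ is not a shape equivalence.
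\end{proof}

Theorems \ref{main} and \ref{mainCE} show that the following known results do not extend from compact ANRs to locally equiconnected compacta:
\begin{enumerate}
\item $SP(S^n)\in AE(X)$ implies $S^n\in AE(X)$ (see \ref{classical}). For every $n\ge5$ this fails for $X^+$.
\item A compact ANR with trivial homotopy groups is contractible. The compactum $X$ shows that a locally equiconnected compactum of finite cohomological dimension need not even have the homotopy type of a CW complex.
\item A cell-like map from a closed manifold onto an ANR is a homotopy equivalence and does not raise dimension (see \cite{La} and \ref{classical}).
\end{enumerate}

\begin{Rem}
We do not claim that the number $5$ is optimal. Lemma \ref{localize} requires $3$-connected spaces, which is why \ref{resolution} keeps the $4$-skeleton. The cylinder in \ref{cone} adds one more dimension. Since $\dim_\Z X\le1$ implies $\dim X\le1$, three values remain undecided.
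\end{Rem}

\begin{Problem}
Is a locally contractible compactum $X$ finite-dimensional if $\dim_\Z X$ equals $2$, $3$, or $4$?
\end{Problem}

\begin{Problem}
Does every compactum of finite integral cohomological dimension embed in a locally contractible compactum of finite integral cohomological dimension?
\end{Problem}

\begin{Problem}
Does $\dim X=\dim_\Z X$ hold for compacta with a basis of contractible open sets?
\end{Problem}

\end{document}
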